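\documentclass[oneside,british]{amsart}
\usepackage[T1]{fontenc}
\usepackage{babel,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\hm}{\widehat{\mu}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dz}[1]{\Vert #1\Vert_{\Z}}

\begin{document}

\title[On normality with respect to matrices]{On normality with respect to matrices: Schmidt's conjecture and self-affine measures}
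\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove W.~M.~Schmidt's 1964 conjecture: if $S$ and $T$ are ergodic matrices and every $S$-normal vector is $T$-normal, then $S^{r}=T^{s}$ for some $r,s\ge1$. We also determine, in algebraic terms, the self-affine iterated function systems on $\R^{d}$ which generate a measure having an affine image that is not pointwise $T$-normal. No separation, commutativity or proximality is assumed.
\end{abstract}

\maketitle

\section{Introduction and the main results}

\subsection{Introduction}

Call an invertible rational $d\times d$ matrix $T$ \emph{ergodic} if its eigenvalues are algebraic integers and none of them is a root of unity. The integer matrices of this kind are the ergodic endomorphisms of $\R^{d}/\Z^{d}$. A vector $x\in\R^{d}$ is \emph{$T$-normal} if $(T^{n}x)_{n\ge1}$ is equidistributed modulo $\Z^{d}$, and $\cN(T)$ denotes the set of such vectors. A measure is \emph{pointwise $T$-normal} if it gives full mass to $\cN(T)$. For $d=1$ this is the usual normality to an integer base, and there is the following classical result.

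\begin{thm}[Cassels \cite{Ca}, Schmidt \cite{Sc1}]
The middle-third Cantor measure is pointwise normal to every base which is not a power of $3$. For integers $a,b\ge2$ we have $\cN(a)\subset\cN(b)$ if and only if $a^{r}=b^{s}$ for some $r,s\ge1$.
\end{thm}

This paper extends both statements to $\R^{d}$. The second was taken up by Schmidt \cite{Sc2} in 1964. He proved it for commuting ergodic matrices $S,T$ when all eigenvalues of $T$ lie outside the unit circle, and conjectured that both restrictions are superfluous. The restriction on the eigenvalues was removed some thirty years later.

\begin{thm}[Brown--Moran \cite{BM}]
If $S$ and $T$ are commuting ergodic matrices and $\cN(S)\subset\cN(T)$, then $S^{r}=T^{s}$ for some $r,s\ge1$.
\end{thm}

Brown, Moran and Pollington \cite{BMP} settled the conjecture for $d=2$. As far as we know, the noncommuting case has remained open for every $d\ge3$.

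The first statement belongs to fractal geometry. A \emph{self-affine IFS} is a finite family $\Phi=\{\varphi_{i}(x)=A_{i}x+a_{i}\}_{i=1}^{\ell}$ with $A_{i}\in GL_{d}(\R)$ and $\Vert A_{i}\Vert<1$. We call it \emph{affinely irreducible} if its attractor $K$ lies in no affine hyperplane. Each probability vector $p$ determines a \emph{self-affine measure} $\mu_{p}=\sum_{i}p_{i}\cdot\varphi_{i}\mu_{p}$. We write $p>0$ when all the $p_{i}$ are positive.

On the line much is known. Hochman and Shmerkin \cite{HS} proved, under a separation condition, that such measures are pointwise normal to base $b$ whenever some contraction ratio is not a rational power of $b$ in modulus. Overlapping systems are treated in \cite{ABS,BKPW}. Algom, Rodriguez Hertz and Wang \cite{AHW} showed that a self-similar measure on $\R$ whose Fourier transform vanishes at infinity is pointwise normal to all bases. In higher dimensions, Dayan, Ganguly and Weiss \cite{DGW} dealt with systems whose linear parts are negative powers of $T$, and Host \cite{Hos} with measures invariant under a second toral endomorphism.

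The decay of the Fourier transform itself is understood for self-similar systems on $\R^{d}$ by Rapaport \cite{Ra}, for proximal and totally irreducible systems by Li and Sahlsten \cite{LS}, and for homogeneous self-affine systems by Feng and Yi \cite{FY}. Our approach to self-affine measures grows out of \cite{Ra}.

\subsection{The main results}

We write $A^{*}$ for the transpose of $A$. A vector $m\in\Q^{d}$ is \emph{shared} by $S$ and $T$ if there are $r,s\ge1$ with $(S^{*})^{rn}m=(T^{*})^{sn}m$ for all $n\ge0$.

\begin{thm}\label{thm:schmidt}
Let $T$ be an ergodic $d\times d$ matrix, and let $\mathcal{S}$ be any family of ergodic $d\times d$ matrices. If every $m\in\Z^{d}\setminus\{0\}$ is shared by $T$ and some member of $\mathcal{S}$, then $\bigcap_{S\in\mathcal{S}}\cN(S)\subset\cN(T)$. Otherwise $\bigcap_{S\in\mathcal{S}}\cN(S)\setminus\cN(T)$ has Hausdorff dimension $d$.

In particular, for ergodic $S$ and $T$ we have $\cN(S)\subset\cN(T)$ if and only if $S^{r}=T^{s}$ for some $r,s\ge1$.
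\end{thm}

Our second theorem needs some terminology. Two complex numbers $\theta,\lambda$ are \emph{commensurable} if $\theta^{a}=\lambda^{b}$ for some integers $a,b\ge1$. Let $G$ be the group of affine maps generated by $\Phi$.

\begin{defn}\label{def:pv}
Let $\theta$ be an algebraic integer with $|\theta|>1$ and with no conjugate on the unit circle. Let $\theta=\theta_{1},\dots,\theta_{k}$ be its conjugates of modulus greater than one; these form a P.V. $k$-tuple in the terminology of \cite{Ra}. We say that $\Phi$ has a \emph{P.V. factor with multiplier $\theta$} if there are a subgroup $G'\le G$ of finite index, a surjective homomorphism $\mathsf{n}:G'\to\Z$ and nonconstant affine maps $f_{1},\dots,f_{k}:\R^{d}\to\C$ with the following property. For each $\varphi\in G'$ there is $P_{\varphi}\in\Q[X]$ such that
\begin{equation}\label{eq:factor}
f_{j}\circ\varphi=\theta_{j}^{-\mathsf{n}(\varphi)}f_{j}+P_{\varphi}(\theta_{j})\quad\text{for }1\le j\le k.
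\end{equation}
\end{defn}

\begin{thm}\label{thm:main}
Let $\Phi$ be an affinely irreducible self-affine IFS on $\R^{d}$, and let $T$ be an ergodic $d'\times d'$ matrix with $1\le d'\le d$. The following are equivalent.
\begin{enumerate}
\item There are $p>0$ and a surjective affine map $\pi:\R^{d}\to\R^{d'}$ such that $\pi\mu_{p}$ is not pointwise $T$-normal.
\item $\Phi$ has a P.V. factor whose multiplier is commensurable with an eigenvalue of $T$.
\end{enumerate}
\end{thm}

Some comments are in order.
\begin{itemize}
\item The cylinders of $\Phi$ may overlap arbitrarily, and $T$ need not be expanding, hyperbolic or diagonalisable.
\item Neither quantifier in (1) can be dropped. By Fubini's theorem, almost every translate of any finite measure is pointwise $T$-normal. Also, Lebesgue measure on $[0,1]$ is generated by $\{x/2,(x+1)/2\}$, which has a P.V. factor. When (2) holds we do not decide which individual pairs $(p,\pi)$ are exceptional.
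\item When (2) holds, the proof gives $p$ and $\pi$ with $\pi\mu_{p}(\cN(T))=0$.
\end{itemize}

\begin{cor}
Let $\Phi$ and $T$ be as in Theorem \ref{thm:main}, and assume one of the following.
\begin{enumerate}
\item For some product $A$ of the matrices $A_{i}$, no eigenvalue of $A^{-1}$ is commensurable with an eigenvalue of $T$.
\item $d\ge3$, and the $A_{i}$ preserve no finite union of nonzero proper subspaces.
\end{enumerate}
Then $\pi\mu_{p}$ is pointwise $T$-normal for every $p>0$ and every surjective affine $\pi$.
\end{cor}

\begin{proof}
Suppose that $\Phi$ has a P.V. factor with multiplier $\theta$. Every element of $G$ has a positive power in $G'$. By \eqref{eq:factor}, some positive power of $\theta$ is therefore an eigenvalue of a positive power of $A^{-1}$. Moreover, the kernel of the linear part of $f_{1}$ has codimension $1$ or $2$, and has a finite orbit under the $A_{i}$. So each assumption rules out condition (2) of Theorem \ref{thm:main}.
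\end{proof}

\subsection{Examples}

\begin{example}
Let $\varphi_{1}(x,y)=(x/2,y/4)$ and $\varphi_{2}(x,y)=(y/2+1,x/2)$. The linear parts have no common invariant line. Still, the elements of $G$ with diagonal linear part form a subgroup of index $2$, and $f_{1}(x,y)=x$ gives a P.V. factor with multiplier $2$. This is why Definition \ref{def:pv} involves a subgroup.
\end{example}

\begin{example}
Let $T$ be the companion matrix of a Salem number. Every power of an eigenvalue of $T$ has a conjugate on the unit circle, so condition (2) of Theorem \ref{thm:main} never holds. Self-affine measures therefore cannot separate $\cN(T)$ from $\cN(S)$, and Theorem \ref{thm:schmidt} requires other measures.
\end{example}

\begin{example}
Let $d=2$ and $T=2I$, and let $\mathcal{S}$ consist of the integer matrices with eigenvalues $2$ and $3$. No member of $\mathcal{S}$ has a power in common with $T$. However, each $m\in\Z^{2}\setminus\{0\}$ satisfies $S^{*}m=2m$ for some $S\in\mathcal{S}$, and so $\bigcap_{S\in\mathcal{S}}\cN(S)\subset\cN(T)$.
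\end{example}

\subsection{About the proof}

The plan for Theorem \ref{thm:main} is taken from \cite{Ra}. One follows a frequency $\xi$ along the random walk generated by the $A_{i}^{*}$, and uses that $|\hm|$ is a submartingale along this walk. If $\hm$ does not decay, one first reduces to a discrete, essentially cyclic, group. Two words with the same linear part, a device of Varj\'u and Yu \cite{VY}, then bound the total distance to the integers accumulated over all scales. Pisot's theorem turns this bound into a P.V. tuple. Maximum principles for $|\hm|$ like those below also appear in Br\'emont \cite{Br}.

In \cite{Ra} the reduction to a discrete group comes from a renewal theorem on $\R\times O(d)$. We know of no such theorem for arbitrary matrices, and we replace it by a counting argument. Consider the frequencies at which $|\hm|$ is large and nearly harmonic. Two of them cannot be at distance about $1$ from each other. Running the walk until they become bounded, we find that only $O(n)$ of them, at mutual distances greater than $1$, have norm at most $2^{n}$.

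A stopping time argument, modelled on \cite{Ho,AHW}, shows that failure of normality puts a positive proportion of a linear recurrence sequence into this thin set. The images of these terms under the walk lie in it as well. The pigeonhole principle then forces the shift on the recurrence to agree with an element of the group, and forces the group to act virtually cyclically on a subspace.

For Theorem \ref{thm:schmidt} we use a similar pigeonhole argument, with a Riesz product in place of $\mu$. Riesz products were already used for this problem in \cite{BM}. For them an analogue of the bound over all scales can be read off the Fourier coefficients: a large coefficient is a sum of boundedly many terms of a $T^{*}$-orbit. The work lies in showing that an $S^{*}$-orbit which visits such sums with positive density is itself an orbit of a power of $T^{*}$. This is a matrix relative of a theorem of Senge and Straus \cite{SS}. The argument gives no rate of decay, and we compensate by using a very sparse product.

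\subsection*{Organisation of the paper}

Section \ref{sec:prel} contains notation and facts about recurrences. Section \ref{sec:weyl} reduces normality to Fourier decay along recurrences. Section \ref{sec:red} produces a cyclic action when this decay fails, and Section \ref{sec:disc} studies such actions. Riesz products are treated in Section \ref{sec:riesz}. Both theorems are proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prel}

\subsection{General notations}

Put $e(t)=e^{2\pi it}$ and $\hm(\xi)=\int e(\ip{\xi}{x})\,d\mu(x)$. The pairing $\ip{\cdot}{\cdot}$ is extended bilinearly to $\C^{d}$, and $\dz{t}$ is the distance from $t$ to $\Z$. The letter $C$ denotes positive constants which may change from line to line.

In Sections \ref{sec:prel}--\ref{sec:disc} we fix an affinely irreducible $\Phi$. Except in Section \ref{sub:constr} we also fix $p>0$, and write $\mu=\mu_{p}$. After conjugating by a translation we may assume that $a_{1}=0$, so that $0\in K$. For a word $w=i_{1}\dots i_{n}$ write
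\[
\varphi_{w}=\varphi_{i_{1}}\circ\dots\circ\varphi_{i_{n}},\qquad\varphi_{w}(x)=A_{w}x+a_{w},\qquad B_{w}=A_{w}^{*},\qquad p_{w}=p_{i_{1}}\cdots p_{i_{n}}.
\]
Thus $B_{wu}=B_{u}B_{w}$. For $\varphi\in G$ let $B_{\varphi}$ be the transpose of the linear part of $\varphi$. Fix $0<\kappa<\rho<1$ with $\kappa|\xi|\le|B_{i}\xi|\le\rho|\xi|$ for all $i$ and $\xi$.

If every infinite sequence has exactly one prefix in the finite set $\mathcal{W}$, then
\begin{equation}\label{eq:cut}
\hm(\xi)=\sum_{w\in\mathcal{W}}p_{w}\,e(\ip{\xi}{a_{w}})\,\hm(B_{w}\xi).
\end{equation}
We have $|\hm(v)|<1$ for $v\ne0$. Indeed, otherwise $K$ lies in a discrete family of parallel hyperplanes. Then a small cylinder $\varphi_{w}(K)$ lies in one hyperplane, and hence so does $K$.

Let $\omega$ be a random sequence with law $p^{\mathbb{N}}$, let $\omega|n$ be its prefix of length $n$, and let $\F_{n}$ be the $\sigma$-algebra generated by this prefix. The point $X=\lim a_{\omega|n}$ has law $\mu$. For $\xi\in\R^{d}$ set $\xi(n)=B_{\omega|n}\xi$, and consider the martingale
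\[
M_{n}^{\xi}:=\E[e(\ip{\xi}{X})\mid\F_{n}]=e(\ip{\xi}{a_{\omega|n}})\,\hm(\xi(n)).
\]
A function $F$ is \emph{subharmonic} if $F(\xi)\le\sum_{i}p_{i}F(B_{i}\xi)$. Both $|\hm|$ and $|\hm|^{2}$ are subharmonic. By repeatedly choosing a letter which does not decrease $F$, we obtain:
\begin{equation}\label{eq:descent}
\text{if }|\xi|\ge R>0,\text{ then }R\le|B_{w}\xi|<R/\kappa\text{ and }F(B_{w}\xi)\ge F(\xi)\text{ for some }w.
\end{equation}

Let $G'\le G$ have finite index. Its Schreier graph with respect to $\Phi$ is finite and strongly connected. Hence for each $\psi\in G$ there is a word $w$ with $\psi\varphi_{w}\in G'$. Moreover, $G'$ is generated by the maps $\varphi_{w}$ which it contains, since in such a graph the directed loops generate the fundamental group. The first fact shows that $\{a_{w}:\varphi_{w}\in G'\}$ is dense in $K$, and so spans $\R^{d}$.

\subsection{Ergodic matrices}

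Let $T$ be ergodic. By Kronecker's theorem, each eigenvalue of $T$ has a conjugate of modulus greater than one. So every nonzero rational vector has a nonzero component in the \emph{expanding subspace} of $T$, which is the sum of the generalised eigenspaces for eigenvalues of modulus greater than one. The powers $T^{n}$, $n\ge0$, have bounded denominators, because the characteristic polynomial is monic and integral. The next lemma is essentially contained in \cite{Sc2}.

\begin{lem}\label{lem:powers}
Let $r,N\ge1$. A vector $x$ is $T$-normal if and only if
\[
\frac{1}{n}\sum_{j=1}^{n}e(\ip{k}{T^{rj}x})\to0
\]
for all nonzero $k\in N\Z^{d}$. In that case the same holds for all nonzero $k\in\Q^{d}$.
\end{lem}

\begin{proof}
Every subgroup of finite index in $\Z^{d}$ contains a $T$-invariant one, say $\Delta$. All powers of $T$ act ergodically on $\R^{d}/\Delta$. Assume the stated condition, and let $\nu$ be a limit of the empirical measures of $(T^{rj}x)$ in $\R^{d}/\Delta$. The image of $\nu$ in the finite quotient $\R^{d}/N^{-1}\Z^{d}$ is Haar measure. So $\nu$ is absolutely continuous and $T^{r}$-invariant, and hence it is Haar measure. Applying $T,\dots,T^{r-1}$, we see that $(T^{j}x)$ is equidistributed in $\R^{d}/\Delta$ as well.

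Conversely, let $x$ be $T$-normal. By the case $r=N=1$, the sequence $(T^{j}x)$ is equidistributed in $\R^{d}/\Delta$. Any $\nu$ as above is then at most $r$ times Haar measure, and so it equals Haar measure. Each rational $k$ is a character of some such $\R^{d}/\Delta$.
\end{proof}

\subsection{Linear recurrences}

Let $Q$ be a monic real polynomial with $Q(0)\ne0$, and let $\sigma$ be the shift on two-sided sequences, $(\sigma\zeta)_{j}=\zeta_{j+1}$. A \emph{$Q$-sequence} is a sequence $\zeta$ in a finite-dimensional Euclidean space with $Q(\sigma)\zeta=0$. Linear maps act on sequences termwise, and they commute with $\sigma$. Let $Q_{a}$ be the monic polynomial whose roots, with multiplicities, are the $a$-th powers of those of $Q$. Then $Q_{a}(\sigma^{a})\zeta=0$.

We call $Q$ \emph{nondegenerate} if no quotient of two distinct roots is a root of unity. An invertible matrix is nondegenerate if its characteristic polynomial is. Every invertible matrix has a nondegenerate power. By Hermite interpolation, a nondegenerate matrix $g$ is a polynomial in $g^{b}$ for each integer $b\ne0$.

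\begin{lem}\label{lem:block}
Let $Q$ be nondegenerate and $\alpha>0$. For every sufficiently large $L$ there is $\beta>0$ such that, for every $Q$-sequence $\zeta$ and every $I\subset\{1,\dots,L\}$ with $|I|\ge\alpha L$,
\[
\max_{j\in I}|\zeta_{j}|\ge\beta\max_{1\le j\le L}|\zeta_{j}|.
\]
In particular $\zeta$ is determined by its restriction to $I$.
\end{lem}

\begin{proof}
By Szemer\'edi's theorem \cite{Sz}, $I$ contains an arithmetic progression of length $\deg Q$, with difference $q$ say. If $\zeta$ vanishes on it, then the recurrence $Q_{q}$ shows that $\zeta$ vanishes on the whole two-sided progression. Write $\zeta_{j}=\sum_{\lambda}P_{\lambda}(j)\lambda^{j}$. The numbers $\lambda^{q}$ are distinct, so all the $P_{\lambda}$ vanish. Thus both maxima are norms on the space of $Q$-sequences, and there are only finitely many sets $I$.
\end{proof}

We split $\{1,\dots,s\}$ into \emph{blocks} of $L$ consecutive integers, discarding fewer than $L$ at the end. Call $j$ \emph{small} if $|\zeta_{j}|$ is less than $\beta$ times the maximum of $|\zeta|$ over its block. By the lemma, each block contains fewer than $\alpha L$ small indices. We also note that a set of at least $\alpha s$ indices has at least $\alpha L/2$ elements in each of at least $\alpha s/(2L)-1$ blocks.

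\begin{lem}\label{lem:orbit}
Let $Q$ be nondegenerate, let $g$ be invertible with $\Vert g\Vert<1$, and let $\alpha>0$. For all sufficiently large $s$ the following holds. If $\zeta$ is a $Q$-sequence and at least $\alpha s$ of $\zeta_{1},\dots,\zeta_{s}$ lie in the $\langle g\rangle$-orbit of one nonzero vector, then $\sigma^{a}\zeta=g^{b}\zeta$ for some $a\ge1$ and $b\in\Z$.
\end{lem}

\begin{proof}
Take $L,\beta$ from Lemma \ref{lem:block} for the density $\alpha/4$. In at least $\alpha s/(2L)-1$ blocks there is a set $I$ of at least $\alpha L/4$ indices which are not small and satisfy $\zeta_{j}=g^{m_{j}}y$. Here $y$ is the given vector. For $j,j'\in I$ we have $\Vert g\Vert^{|m_{j}-m_{j'}|}\ge\beta$. So the position of $I$ in its block and the differences $m_{j}-m_{j'}$ take boundedly many values. If $s$ is large, two blocks, starting after $t$ and $t'>t$, carry the same data. Then for some $b$ the $Q$-sequence $\sigma^{t'}\zeta-g^{b}\sigma^{t}\zeta$ vanishes at $\alpha L/4$ or more of the indices $1,\dots,L$, and so it is zero.
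\end{proof}

\section{Stopping times and Weyl sums}\label{sec:weyl}

In this section and the next, $Q$ is nondegenerate and all its roots have modulus greater than one. Let $\V$ be the space of $Q$-sequences in $\R^{d}$, with the norm $\Vert\zeta\Vert^{2}=\sum_{j\le0}|\zeta_{j}|^{2}$. Then
\[
\Vert\sigma\zeta\Vert\ge\Vert\zeta\Vert,\qquad|\zeta_{j}|\le\Vert\sigma^{j}\zeta\Vert,\qquad\kappa\Vert\zeta\Vert\le\Vert B_{i}\zeta\Vert\le\rho\Vert\zeta\Vert,
\]
and $\Vert\sigma^{-n}\Vert\to0$ exponentially. In particular \eqref{eq:descent} also holds in $\V$. Set
\[
F_{L}(\zeta)=\frac{1}{L}\sum_{j=1}^{L}|\hm(\zeta_{j})|^{2},\qquad c(Q)=\inf_{L\ge1}\ \limsup_{\Vert\zeta\Vert\to\infty}F_{L}(\zeta).
\]

\begin{prop}\label{prop:weyl}
Suppose that $c(Q)=0$. Let $0\ne\zeta\in\V$, let $\eta_{n}\in\R^{d}$ grow at most polynomially, and let $t_{n}\in\R$. Then
\[
\frac{1}{N}\sum_{n=1}^{N}e(\ip{\zeta_{n}+\eta_{n}}{x}+t_{n})\to0\quad\text{for }\mu\text{-a.e. }x.
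\]
\end{prop}

\begin{proof}
Let $\epsilon>0$. Choose $L$ and $R$ so that $F_{L}(\zeta')\le\epsilon^{2}$ whenever $\Vert\zeta'\Vert\ge\kappa R$. For $b\ge0$ put
\[
Y_{b}=\frac{1}{L}\sum_{n=bL+1}^{bL+L}e(\ip{\zeta_{n}+\eta_{n}}{X}+t_{n}),\qquad\tau_{b}=\min\{i:\Vert B_{\omega|i}\sigma^{bL}\zeta\Vert\le R\}.
\]
The $\tau_{b}$ are bounded stopping times, and $\tau_{b}\le\tau_{b+1}$. Since $\Vert\sigma^{bL}\zeta\Vert$ grows exponentially, $\tau_{b}\ge b/C$ for large $b$. Hence $\eta_{n}(\tau_{b})\to0$ uniformly in $\omega$, for $n$ in the range of $Y_{b}$. For large $b$ the norm of $B_{\omega|\tau_{b}}\sigma^{bL}\zeta$ is at least $\kappa R$. By Cauchy--Schwarz and the uniform continuity of $\hm$,
\[
\bigl|\E[Y_{b}\mid\F_{\tau_{b}}]\bigr|\le\frac{1}{L}\sum_{n=bL+1}^{bL+L}\bigl|\hm(\zeta_{n}(\tau_{b})+\eta_{n}(\tau_{b}))\bigr|\le2\epsilon\quad\text{for large }b.
\]

Next, $e(\ip{\xi}{X})$ differs from $e(\ip{\xi}{a_{\omega|i}})$ by at most $C|\xi(i)|$. Also $|\zeta_{bL+j}(\tau_{b+h})|\le\Vert\sigma^{j-hL}\Vert R$. So we can fix $h$ such that $|Y_{b}-\E[Y_{b}\mid\F_{\tau_{b+h}}]|\le\epsilon$ for large $b$.

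The variables $Z_{b}=\E[Y_{b}\mid\F_{\tau_{b+h}}]-\E[Y_{b}\mid\F_{\tau_{b}}]$ are bounded, and $Z_{b}$ is orthogonal to $Z_{b'}$ when $b'\ge b+h$. By the strong law for bounded orthogonal variables, their averages tend to $0$ almost surely. So the averages of $Y_{b}$ almost surely have upper limit at most $3\epsilon$ in modulus. Let $\epsilon\to0$.
\end{proof}

\section{Reduction to the discrete case}\label{sec:red}

Fix $M\ge1$ such that $g:=B_{1}^{M}$ is nondegenerate.

\begin{defn}
A \emph{cyclic piece} of $\mu$ is a $g$-invariant subspace $U\subset\R^{d}$, together with a subgroup $G'\le G$ of finite index containing $\varphi_{1}^{M}$, such that
\begin{enumerate}
\item for each $\varphi\in G'$ there is $\mathsf{n}(\varphi)\in\Z$ with $B_{\varphi}=g^{\mathsf{n}(\varphi)}$ on $U$;
\item there are $\xi_{n}\in U$ with $|\xi_{n}|\to\infty$ and $\inf_{n}|\hm(\xi_{n})|>0$.
\end{enumerate}
\end{defn}

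This section is devoted to the following statement.

\begin{prop}\label{prop:red}
If $c(Q)>0$, then $\mu$ has a cyclic piece $(U,G')$ such that every eigenvalue of $g^{-1}|_{U}$ is commensurable with a root of $Q$.
\end{prop}

\subsection{Counting frequencies}

For $\xi\in\R^{d}$, $q\ge1$ and $R\ge1$, let $\tau=\min\{n\ge0:|\xi(n)|\le R\}$ and define
\begin{align*}
V_{q}(\xi)&=\E|M_{q}^{\xi}-M_{0}^{\xi}|^{2}=\E|\hm(\xi(q))|^{2}-|\hm(\xi)|^{2},\\
H_{R}(\xi)&=\E|\hm(\xi(\tau))|^{2}=|\hm(\xi)|^{2}+\E|M_{\tau}^{\xi}-M_{0}^{\xi}|^{2}.
\end{align*}
The function $H_{R}$ is subharmonic. For $|\xi|>R$ this follows from the Markov property, and for $|\xi|\le R$ from the subharmonicity of $|\hm|^{2}$.

\begin{lem}\label{lem:sep}
For $\xi,\xi'\in\R^{d}$, $v=\xi'-\xi$ and $q\ge1$,
\[
(1-|\hm(v)|)\max\{|\hm(\xi)|,|\hm(\xi')|\}\le\max\{V_{q}(\xi),V_{q}(\xi')\}^{1/2}+C\rho^{q}|v|.
\]
\end{lem}

\begin{proof}
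We have
\[
\hm(\xi')-\hm(\xi)\hm(v)=\E\bigl[(e(\ip{\xi}{X})-M_{0}^{\xi})\,e(\ip{v}{X})\bigr].
\]
Replacing $X$ by $a_{\omega|q}$ in the last factor costs at most $C\rho^{q}|v|$, and makes that factor $\F_{q}$-measurable. So the left side has modulus at most $V_{q}(\xi)^{1/2}+C\rho^{q}|v|$. By symmetry we may assume that $|\hm(\xi')|\ge|\hm(\xi)|$, and the lemma follows.
\end{proof}

Call a set \emph{separated} if its points are at mutual distances greater than $1$.

\begin{lem}\label{lem:count}
For every $\epsilon>0$ there is $0<\delta<1$ with the following property. For each $R\ge1$ there is $C_{R}$ such that, for all $n\ge1$, every separated subset of
\[
\mathcal{E}=\{\xi:|\hm(\xi)|\ge\epsilon\text{ and }H_{R}(\xi)-|\hm(\xi)|^{2}\le\delta\}
\]
has at most $C_{R}\,n$ points of norm at most $2^{n}$.
\end{lem}

\begin{proof}
Call $\xi$ \emph{flat} if $|\hm(\xi)|\ge\epsilon/2$ and $V_{q}(\xi)\le\delta_{0}$. Since $\max_{\kappa\le|v|\le1}|\hm(v)|<1$, Lemma \ref{lem:sep} allows us to choose $q$ and $\delta_{0}>0$ so that the distance between two flat points never lies in $[\kappa,1]$.

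Put $R'=\kappa^{-q}R$ and let $\xi\in\mathcal{E}$. By Doob's inequality, the probability that $|\hm(\xi(i))|<\epsilon/2$ for some $i\le\tau$ is at most $4\delta/\epsilon^{2}$. If $|\xi(i)|>R'$ then $\tau>i+q$. So, by orthogonality of martingale increments,
\[
\E\sum_{i:\,|\xi(i)|>R'}V_{q}(\xi(i))\le q\,\E|M_{\tau}^{\xi}-M_{0}^{\xi}|^{2}\le q\delta.
\]
Choose $\delta$ with $4\delta/\epsilon^{2}+q\delta/\delta_{0}\le1/2$. Then with probability at least $1/2$, all the points $\xi(i)$ of norm greater than $R'$ are flat.

Now let $\mathcal{A}\subset\mathcal{E}$ be a separated set of points of norm at most $2^{n}$. There is a single $\omega$ for which this event occurs for at least half of the points of $\mathcal{A}$. Sort these points according to the first time $i$ with $|\xi(i)|\le R'$. There are at most $Cn$ possible times. The class $i=0$ is a separated subset of the ball of radius $R'$.

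Let $\xi\ne\xi'$ be in the same class $i\ge1$. Their distance is initially greater than $1$, and one step multiplies it by at least $\kappa$. It avoids $[\kappa,1]$ up to time $i-1$, so it is still greater than $1$ at that time. Thus at time $i-1$ the class is mapped injectively onto a separated subset of the ball of radius $R'/\kappa$. The size of each class is therefore bounded in terms of $R'$.
\end{proof}

\subsection{Recurrences with thin orbits}

\begin{lem}\label{lem:thin}
Suppose that $c(Q)>0$. Then there is $C_{0}$ such that the following holds for arbitrarily large $s$. There are $J\subset\{1,\dots,s\}$ with $|J|\ge s/C_{0}$, and $\zeta^{(1)},\zeta^{(2)},\ldots\in\V$, such that $|\zeta_{j}^{(n)}|\to\infty$ and $|\hm(\zeta_{j}^{(n)})|\ge1/C_{0}$ for $j\in J$, and
\[
\#\{B_{u}\zeta_{j}^{(n)}:j\in J,\ |u|\le s\}\le C_{0}s\quad\text{for all }n.
\]
\end{lem}

\begin{proof}
Write $c=c(Q)$ and $\epsilon=\sqrt{c}/4$. Take $\delta$ from Lemma \ref{lem:count}, and put $\delta'=c\delta/64$.

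\emph{Step 1: the choice of $R$.} Choose $s_{0}$ and $R_{0}\ge1$ with $F_{s_{0}}(\zeta)\le c+2\delta'$ for $\Vert\zeta\Vert\ge R_{0}$. Set $R=\Vert\sigma\Vert^{s_{0}}R_{0}/\kappa$ and $H=H_{R}$. Given $\Vert\zeta\Vert\ge R_{0}$, stop the walk when $\Vert B_{\omega|i}\zeta\Vert<R_{0}/\kappa$ for the first time. At that time the norm is still at least $R_{0}$, while the terms with indices $1,\dots,s_{0}$ have norm at most $R$. By optional stopping, the average of $H(\zeta_{j})$ over these indices is at most $c+2\delta'$. Applying this to the shifts of $\zeta$, we get
\begin{equation}\label{eq:H}
\frac{1}{s}\sum_{j=1}^{s}H(\zeta_{j})\le c+2\delta'\quad\text{whenever }s_{0}\mid s\text{ and }\Vert\zeta\Vert\ge R_{0}.
\end{equation}
Let $\mathcal{E}$ be the set in Lemma \ref{lem:count} for this $R$. From now on $s$ is a fixed large multiple of $s_{0}$, and the constants do not depend on $s$.

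\emph{Step 2: extremal sequences.} The function
\[
\Psi(\zeta)=\frac{1}{s}\sum_{j=1}^{s}\bigl(|\hm(\zeta_{j})|^{2}+\delta'H(\zeta_{j})^{2}\bigr)
\]
is subharmonic on $\V$. Its upper limit $\Psi^{*}$ at infinity is at least $c$. By \eqref{eq:descent}, for each integer $t\ge1$ there is $\zeta=\zeta^{[t]}$ with $2^{t}\le\Vert\zeta\Vert<2^{t}/\kappa$ and $\Psi(\zeta)\ge\Psi^{*}-1/t$. Since $H$ is nonnegative and subharmonic, for each $q$ we have
\[
\E\Psi(B_{\omega|q}\zeta)-\Psi(\zeta)\ge\frac{1}{s}\sum_{j=1}^{s}\Bigl(V_{q}(\zeta_{j})+\delta'\,\E|H(\zeta_{j}(q))-H(\zeta_{j})|^{2}\Bigr).
\]
The left side has upper limit at most $0$ as $t\to\infty$. Also $p_{u}V_{q}(B_{u}\zeta_{j})\le V_{q+|u|}(\zeta_{j})$. Hence for every word $u$, every $q$ and every $1\le j\le s$,
\begin{equation}\label{eq:flat}
V_{q}(B_{u}\zeta_{j})\to0,\qquad|\hm(B_{u}\zeta_{j})|-|\hm(\zeta_{j})|\to0,\qquad H(B_{u}\zeta_{j})-H(\zeta_{j})\to0.
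\end{equation}

For large $t$ we have $F_{s}(\zeta)\ge c-2\delta'\ge3c/4$. So $|\hm(\zeta_{j})|\ge2\epsilon$ for at least $cs/2$ indices $j$. By \eqref{eq:H}, the average of $H(\zeta_{j})-|\hm(\zeta_{j})|^{2}$ is at most $4\delta'$. So this difference exceeds $\delta/2$ for at most $cs/8$ indices. Finally, the maximum of $|\zeta_{j}|$ over a block is at least $\Vert\zeta\Vert/C$. By Lemma \ref{lem:block} with $\alpha=c/16$, all but $cs/8$ indices therefore satisfy $|\zeta_{j}|\ge\Vert\zeta\Vert/C$.

This leaves a set $J$ of at least $cs/4$ indices satisfying all three conditions. By \eqref{eq:flat}, for large $t$ the points
\begin{equation}\label{eq:points}
B_{u}\zeta_{j}\qquad(j\in J,\ |u|\le s)
\end{equation}
all belong to $\mathcal{E}$. Their norms lie between $2^{t-Cs}$ and $2^{t+Cs}$.

\emph{Step 3: counting.} Let $N(i)$ be the largest size of a separated subset of $\mathcal{E}\cap\{2^{i}\le|\xi|<2^{i+1}\}$. Applying Lemma \ref{lem:count} to the even and the odd shells separately gives $\sum_{i\le n}N(i)\le Cn$. So there are infinitely many $t$ for which the sum of $N(i)$, over the shells that can contain the points \eqref{eq:points}, is at most $Cs$. We restrict to such $t$.

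Pass to a subsequence along which $J$ is constant, and along which the difference of any two of the points \eqref{eq:points} either converges or tends to infinity. By \eqref{eq:flat} and Lemma \ref{lem:sep}, a finite limit $v$ satisfies $|\hm(v)|=1$, and so $v=0$. Call two pairs $(u,j)$ equivalent if the corresponding difference tends to $0$. Representatives of the classes eventually form a separated subset of $\mathcal{E}$, so there are at most $Cs$ classes.

Let $\mathcal{K}\subset\V$ be the subspace on which $B_{u}\zeta_{j}=B_{u'}\zeta_{j'}$ for all equivalent pairs. As $\V$ has finite dimension, the distance from $\zeta^{[t]}$ to $\mathcal{K}$ tends to $0$ along our subsequence. The orthogonal projections of $\zeta^{[t]}$ onto $\mathcal{K}$ eventually have the required properties.
\end{proof}

\subsection{Proof of Proposition \ref{prop:red}}

Let $C_{0}$ be as in Lemma \ref{lem:thin}, and put $C_{1}=\lceil2MC_{0}\rceil$. Let $\mathcal{X}_{t}$ be the set of $z\in\R^{d}$ for which $\{B_{u}z:|u|\le t\}$ is covered by $C_{1}$ orbits of $\langle g\rangle$. If $z\ne0$ and $B_{u}z=g^{i}B_{u'}z$ with $|u|,|u'|\le t$, then $|i|\le Ct$. So $\mathcal{X}_{t}$ is a finite union of subspaces. These algebraic sets decrease with $t$, and hence they are all equal to one set $\mathcal{X}$ for large $t$.

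Take $s$ large in Lemma \ref{lem:thin}, and let $\zeta=\zeta^{(n)}$ with $n$ large. If $j\in J$ and $|u|\le s/2$, the vectors $g^{i}B_{u}\zeta_{j}$ with $0\le i\le s/(2M)$ are distinct, and they belong to the set counted in that lemma. Hence $\{B_{u}\zeta_{j}:j\in J,\ |u|\le s/2\}$ is covered by $C_{1}$ orbits. This has two consequences.

First, $\zeta_{j}\in\mathcal{X}$ for $j\in J$. Second, at least $s/(C_{0}C_{1})$ of these terms lie in a single orbit. Lemma \ref{lem:orbit} then gives $\sigma^{a}\zeta=g^{b}\zeta$ with $a\ge1$. As $\sigma$ expands and $g$ contracts, $b<0$. It follows that $Q_{a}(g^{b})\zeta_{j}=0$ for all $j$. So $\zeta_{j}$ lies in $U_{Q}$, the real part of the sum of the generalised eigenspaces of $g^{-1}$ whose eigenvalues are commensurable with a root of $Q$.

Fix $j\in J$. After passing to a subsequence, the vectors $\xi_{n}=\zeta_{j}^{(n)}$ lie in one subspace $W\subset\mathcal{X}\cap U_{Q}$. We shall show that $U:=\operatorname{span}\{g^{i}W:i\in\Z\}\subset U_{Q}$ is a cyclic piece. Only the subgroup $G'$ remains to be found.

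Let $y\in\operatorname{Hom}(W,\R^{d})$ be the inclusion map, and let matrices act on this space by composition. Choose $z\in W$ outside those of the countably many subspaces $\ker(B_{u}y-g^{i}B_{u'}y)$ which are proper. Since $z\in\mathcal{X}$, the maps $B_{u}y$, over all words $u$, lie in finitely many $\langle g\rangle$-orbits. Put $\U=\operatorname{span}\{g^{i}y:i\in\Z\}$.

For a word $u$, the sequence $(B_{u}g^{i}y)_{i\in\Z}$ satisfies the recurrence given by the characteristic polynomial of $g$. Its terms with $i\ge0$ lie in the finitely many orbits just mentioned. By Lemma \ref{lem:orbit} there are $a\ge1$ and $b\in\Z$ with
\begin{equation}\label{eq:comm}
B_{u}g^{a}=g^{b}B_{u}\quad\text{on }\U.
\end{equation}
Here $b\ne0$, because $g$ is a contraction. Since $g$ is a polynomial in $g^{a}$ and also in $g^{b}$,
\[
B_{u}\U=\operatorname{span}\{B_{u}g^{ai}y:i\in\Z\}=\operatorname{span}\{g^{i}B_{u}y:i\in\Z\}.
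\]
This space depends only on the orbit of $B_{u}y$. So there are finitely many spaces $B_{u}\U$. Each $B_{i}$ maps this finite family injectively into itself, and hence permutes it. Consequently $G_{1}=\{\varphi\in G:B_{\varphi}\U=\U\}$ has finite index in $G$, and it contains $\varphi_{1}^{M}$.

Let $\varphi_{u}\in G_{1}$. Taking determinants in \eqref{eq:comm} gives $a=b$. So $B_{u}$ commutes with $g$ on $\U$, and $B_{u}|_{\U}$ is determined by $B_{u}y$. The maps $\varphi_{u}\in G_{1}$ generate $G_{1}$. Hence $\langle g|_{\U}\rangle$ is central in $\Gamma=\{B_{\varphi}|_{\U}:\varphi\in G_{1}\}$, and the images of these maps form a finite generating subsemigroup of $\Gamma/\langle g|_{\U}\rangle$. A finite subsemigroup of a group is a subgroup, so this quotient is finite.

Thus $G'=\{\varphi\in G_{1}:B_{\varphi}|_{\U}\in\langle g|_{\U}\rangle\}$ has finite index in $G$. Finally, $B_{\varphi}=g^{n}$ on $\U$ means that $B_{\varphi}=g^{n}$ on $U$. \qed

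\section{The discrete case}\label{sec:disc}

The main result of this section is a version of the discrete case of \cite{Ra} which allows a subgroup of finite index and Jordan blocks.

\begin{prop}\label{prop:disc}
If $(U,G')$ is a cyclic piece of $\mu$, then $\Phi$ has a P.V. factor whose multiplier is an eigenvalue of $g^{-1}|_{U}$.
\end{prop}

\subsection{A summability estimate}

\begin{lem}\label{lem:sum}
There is $0\ne z\in U$ such that $\sum_{n\ge0}\dz{\ip{g^{-n}z}{a_{u}}}^{2}<\infty$ for every word $u$ with $\varphi_{u}\in G'$.
\end{lem}

\begin{proof}
Write $G$ as a finite union of cosets $G'\psi_{v}$. For $z\in U$ the orbit $\Omega(z)=\{B_{\varphi}z:\varphi\in G\}$ consists of the points $B_{\psi_{v}}g^{m}z$, $m\in\Z$.

Let $\xi_{n}\in U$ tend to infinity with $|\hm(\xi_{n})|\ge\epsilon>0$. Choose $z_{n}\in\langle g\rangle\xi_{n}$ with $\kappa^{M}\le|z_{n}|\le1$. We may assume that $z_{n}\to z\ne0$. Fix $t\ge0$. By \eqref{eq:descent}, for large $n$ some point $B_{\psi_{v}}g^{m}z_{n}$ has norm in $[\kappa^{-t},\kappa^{-t-1})$ and $|\hm|\ge\epsilon$ there. The exponent $m$ is bounded in terms of $t$. Passing to the limit, we find that
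\[
f(t):=\sup\{|\hm(\xi)|:\xi\in\Omega(z),\ |\xi|\ge\kappa^{-t}\}\ge\epsilon.
\]
The function $f$ is nonincreasing. By \eqref{eq:descent}, the supremum is attained at one of the finitely many points of $\Omega(z)$ with norm in $[\kappa^{-t},\kappa^{-t-1})$. Call this point $y_{t}$.

Let $w\ne w'$ be words of length at most $h\le t$ with $B_{w}y_{t}=B_{w'}y_{t}$. Neither is a prefix of the other, since the $B_{i}$ are strict contractions. So we may apply \eqref{eq:cut} to a set of words of length at most $h$ which contains both. Combining the two corresponding terms gives
\[
f(t)\le\bigl(1-c_{h}\dz{\ip{y_{t}}{a_{w}-a_{w'}}}^{2}\bigr)f(t-h),
\]
where $c_{h}>0$ depends only on $h$ and $p$. Therefore
\begin{equation}\label{eq:tel}
\dz{\ip{y_{t}}{a_{w}-a_{w'}}}^{2}\le\frac{f(t-h)-f(t)}{c_{h}\epsilon},
\end{equation}
and the right side is summable over $t\ge h$.

For each $v$ fix a word $w_{v}$ with $\psi_{v}\varphi_{w_{v}}\in G'$. One of these words maps $y_{t}$ to a point $g^{-m_{t}}z$, whose norm is comparable to $\kappa^{-t}$. So $m_{t}\to\infty$ and $|m_{t+1}-m_{t}|\le C$. For large $n$ let $t(n)$ be the least $t$ with $m_{t}\ge n$. Then $m_{t(n)}-n\le C$, and the fibres of $n\mapsto t(n)$ have bounded size. Appending boundedly many letters $1$, we obtain words $w(n)$ of bounded length with $B_{w(n)}y_{t(n)}=g^{-n}z$.

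Let $u$ be a nonempty word with $\varphi_{u}\in G'$. Then $\mathsf{n}(\varphi_{u})\ge1$. Let $u'$ consist of $M\mathsf{n}(\varphi_{u})$ letters $1$, so that $B_{u}=B_{u'}$ on $U$ and $a_{u'}=0$. Then
\[
\ip{y_{t(n)}}{a_{w(n)u}-a_{w(n)u'}}=\ip{g^{-n}z}{a_{u}}.
\]
The lemma follows by applying \eqref{eq:tel} to the words $w(n)u$ and $w(n)u'$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:disc}}

We need Pisot's theorem with polynomial coefficients \cite{Pi,Ko}.

\begin{thm}\label{thm:pisot}
Let $u_{n}=\sum_{\beta\in\mathcal{B}}R_{\beta}(n)\beta^{n}$ be real for all $n\ge0$, where $\mathcal{B}$ is a finite set of complex numbers of modulus greater than one and the $R_{\beta}$ are nonzero complex polynomials. Suppose that $\sum_{n}\dz{u_{n}}^{2}<\infty$. Then each $\beta\in\mathcal{B}$ is an algebraic integer, and $R_{\beta}$ has coefficients in $\Q(\beta)$. Moreover, if $\iota:\Q(\beta)\to\C$ is an embedding with $|\iota\beta|\ge1$, then $\iota\beta\in\mathcal{B}$ and $R_{\iota\beta}=\iota R_{\beta}$.
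\end{thm}

We recall how this follows from the standard rationality criterion. Let $k_{n}$ be an integer nearest to $u_{n}$. The series $\sum k_{n}X^{n}$ is the quotient of a function in the Hardy space $H^{2}$ by a polynomial. An integer power series of this form is rational \cite[Chapter 1]{BDGPS}. By Fatou's lemma, for large $n$ the sequence $k_{n}$ is an exponential polynomial whose bases are algebraic integers. By uniqueness, this representation is Galois equivariant. Since $k_{n}-u_{n}\to0$, its terms with bases of modulus at least one are exactly the terms of $u_{n}$.

\begin{proof}[Proof of Proposition \ref{prop:disc}]
Let $z$ be as in Lemma \ref{lem:sum}. Write $g^{-n}z=\sum_{\beta}z_{\beta}(n)\beta^{n}$, where $\beta$ runs over the eigenvalues of $g^{-1}|_{U}$ and the $z_{\beta}$ are polynomials with values in $U\otimes\C$. Choose $\theta$ so that $z_{\theta}$ has the largest degree $D$. Let $v_{\beta}$ be the coefficient of $n^{D}$ in $z_{\beta}$. From $g^{-1}z_{\beta}(n)=\beta z_{\beta}(n+1)$ we get $g^{-1}v_{\beta}=\beta v_{\beta}$.

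The vectors $a_{u}$ with $\varphi_{u}\in G'$ span $\R^{d}$, so one of them satisfies $\ip{v_{\theta}}{a_{u}}\ne0$. Apply Theorem \ref{thm:pisot} to $\ip{g^{-n}z}{a_{u}}$. It shows that $\theta$ is an algebraic integer, that its conjugates $\theta=\theta_{1},\dots,\theta_{k}$ of modulus at least one are eigenvalues of $g^{-1}|_{U}$, and that $v_{\theta_{j}}\ne0$ for all $j$. In particular no conjugate has modulus one.

Now let $u$ be any word with $\varphi_{u}\in G'$. By the same theorem, the polynomials $\ip{z_{\theta_{j}}(\cdot)}{a_{u}}$, $1\le j\le k$, either all vanish or are conjugate to each other. In both cases there is $P_{u}\in\Q[X]$ with $\ip{v_{\theta_{j}}}{a_{u}}=P_{u}(\theta_{j})$ for all $j$. Setting $f_{j}(x)=\ip{v_{\theta_{j}}}{x}$, we get
\[
f_{j}(\varphi_{u}x)=\ip{B_{u}v_{\theta_{j}}}{x}+\ip{v_{\theta_{j}}}{a_{u}}=\theta_{j}^{-\mathsf{n}(\varphi_{u})}f_{j}(x)+P_{u}(\theta_{j}).
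\]
As the $\theta_{j}$ are conjugate, the elements of $G'$ satisfying \eqref{eq:factor} form a subgroup. It contains a generating set, so it equals $G'$. The homomorphism $\mathsf{n}$ is onto because $\mathsf{n}(\varphi_{1}^{M})=1$.
\end{proof}

\subsection{Construction of non-normal self-affine measures}\label{sub:constr}

\begin{prop}\label{prop:constr}
Suppose that $\Phi$ has a P.V. factor with multiplier $\theta$. Then there are linearly independent $v_{1},\dots,v_{k}\in\C^{d}$ and a constant $C_{2}$ with the following properties. The vectors $\xi_{n}=\sum_{j}\theta_{j}^{n}v_{j}$ are real, and for every $p>0$,
\[
\limsup_{N\to\infty}\frac{1}{N}\sum_{n=1}^{N}\dz{\ip{\xi_{n}}{x}}\le C_{2}(1-p_{1})\quad\text{for }\mu_{p}\text{-a.e. }x.
\]
\end{prop}

\begin{proof}
Identify $\Q(\theta)$ with its image in $\C^{k}$ under $P(\theta)\mapsto(P(\theta_{j}))_{j}$, and put $f=(f_{1},\dots,f_{k})$. Let $\psi_{o}$, $o\in O$, represent the right cosets of $G'$, with $\psi_{o_{0}}$ the identity. Write $oi$ for the index of the coset of $\psi_{o}\varphi_{i}$.

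For a suitable $N\ge1$, the map $\psi_{o}\varphi_{1}^{N}\psi_{o}^{-1}$ belongs to $G'$. It fixes $\psi_{o}(0)$. Its eigenvalues have modulus less than one, so $\mathsf{n}$ does not vanish at it. Hence \eqref{eq:factor} gives $f(\psi_{o}(0))\in\Q(\theta)$. Consider the linear maps $f^{o}=f\circ\psi_{o}-f(\psi_{o}(0))$. Applying \eqref{eq:factor} to $\psi_{o}\varphi_{i}\psi_{oi}^{-1}$, we obtain integers $n(o,i)$ with
\[
f^{o}\circ\varphi_{i}=\theta^{-n(o,i)}f^{oi}+f^{o}(a_{i}),\qquad f^{o}(a_{i})\in\Q(\theta).
\]
After multiplying $f$ by a positive integer, all the $f^{o}(a_{i})$ lie in $\Z[\theta]$.

Define $v_{j}$ by $f_{j}^{o_{0}}=\ip{v_{j}}{\cdot}$. These vectors are linearly independent, since they are eigenvectors with distinct eigenvalues of $B_{\varphi}$ for any $\varphi$ with $\mathsf{n}(\varphi)=1$.

Given $\omega$, put $o_{m}=o_{m-1}\omega_{m}$ and $S_{m}=\sum_{i=1}^{m}n(o_{i-1},\omega_{i})$. From $f_{1}^{o_{0}}\circ A_{\omega|m}=\theta_{1}^{-S_{m}}f_{1}^{o_{m}}$ we get $S_{m}\ge m/C-C$. Iterating the relation above gives
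\[
f^{o_{0}}(X)=\sum_{m\ge0}\theta^{-S_{m}}f^{o_{m}}(a_{\omega_{m+1}}).
\]
For $P\in\Z[X]$ and $h\in\Z$ the number $\sum_{j}\theta_{j}^{h}P(\theta_{j})$ is real. So $\ip{\xi_{n}}{\cdot}$ is real on $K$, and therefore $\xi_{n}\in\R^{d}$. Moreover, this number is within $C_{P}\delta^{|h|}$ of an integer, for some $\delta<1$ depending only on $\theta$. For $h<0$ this is clear. For $h\ge0$ it holds because the trace of $\theta^{h}P(\theta)$ is an integer and the remaining conjugates of $\theta$ have modulus less than one.

Since $a_{1}=0$, it follows that
\[
\dz{\ip{\xi_{n}}{X}}\le C\sum_{m:\,\omega_{m+1}\ne1}\delta^{|n-S_{m}|}.
\]
Sum this over $n\le N$. Each $m$ contributes at most a constant. For a suitable $C'$, the indices $m>C'N$ contribute $O(1)$ in total. None of the constants depends on $p$, so the law of large numbers completes the proof.
\end{proof}

\section{Riesz products}\label{sec:riesz}

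In this section $T$ is an ergodic $d\times d$ matrix and $0\ne m\in\Z^{d}$. We now write $g=(T^{*})^{q}$, where $q$ is chosen so that $g$ is nondegenerate and each of its eigenvalues of modulus greater than one has modulus at least $4$. Replacing $m$ by a multiple, we assume that $g^{j}m\in\Z^{d}$ for all $j\ge0$. Let $Z_{m}$ be the rational span of $\{g^{j}m\}_{j\in\Z}$.

A \emph{signed sum} of length $h\ge1$ is a vector $\sum_{i=1}^{h}\pm g^{j_{i}}m$ with distinct \emph{exponents} $j_{i}\in\Z$. It has the form $P(g)m$ for a Laurent polynomial $P$. This polynomial does not vanish at numbers of modulus at least $4$. By conjugation it vanishes at no eigenvalue of $g$, and so $P(g)$ is invertible.

There are an eigenvalue $\gamma$ of $g$ with $|\gamma|\ge4$ and a linear functional taking $g^{j}m$ to $\gamma^{j}$ for all $j$. Hence
\begin{equation}\label{eq:diss}
\Bigl|\sum_{j\le J}\epsilon_{j}g^{j}m\Bigr|\ge|\gamma|^{J}/C
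\end{equation}
for finite sums with $\epsilon_{j}\in\{0,\pm1,\pm2\}$ and $\epsilon_{J}\ne0$. In particular a signed sum determines its exponents and signs.

So for $\J\subset\Z_{\ge0}$ the Riesz product
\[
\nu_{\J}=\prod_{j\in\J}\bigl(1+\cos2\pi\ip{g^{j}m}{x}\bigr)\,dx
\]
is a probability measure on $\R^{d}/\Z^{d}$. Its Fourier coefficient is $2^{-h}$ at a signed sum of length $h$ with exponents in $\J$, and it is $0$ at all other nonzero frequencies. Let $u$ be the Fourier transform of $\nu_{\Z_{\ge0}}$, extended by zero to $\Q^{d}$. Then $0\le\widehat{\nu_{\J}}\le u$ for every $\J$.

\subsection{Recurrences among signed sums}

The first lemma is a form of Lenstra's gap principle for lacunary polynomials \cite{Le}.

\begin{lem}\label{lem:gap}
For every finite $\mathcal{Y}\subset\Q^{d}$ and $H\ge1$ there is $\Delta$ with the following property. Suppose that $\sum_{i}g^{j_{i}}y_{i}=0$, where there are at most $H$ terms and $y_{i}\in\mathcal{Y}$, and that no $j_{i}$ lies in $(t,t+\Delta)$. Then $\sum_{j_{i}\le t}g^{j_{i}}y_{i}=0$.
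\end{lem}

\begin{proof}
Otherwise take counterexamples with $\Delta\to\infty$. Along a subsequence the $y_{i}$ are fixed, and each difference $j_{i}-j_{i'}$ is constant or tends to $\pm\infty$. Group together the indices with constant differences. Eventually each group lies on one side of the gap, so some group has a nonzero sum.

Take the highest such group, and write its sum as $g^{j}v$, where $j$ is one of its exponents and $0\ne v\in\Q^{d}$ is fixed. The higher groups sum to zero. Multiply the relation by $g^{-j}$, and take components in the expanding subspace of $g$. The lower terms tend to $0$, so the expanding component of $v$ vanishes. This is impossible for a nonzero rational vector.
\end{proof}

Call a $Q$-sequence $Y$ in $\Q^{d}$ \emph{elementary} if one of its terms is a signed sum, and $\sigma^{a}Y=g^{b}Y$ for some $a\ge1$ and $b\in\Z$.

\begin{lem}\label{lem:split}
Let $Q\in\Q[X]$ be nondegenerate, $h\ge0$ and $\alpha>0$. For all sufficiently large $s$ the following holds. If $\zeta$ is a $Q$-sequence in $\Q^{d}$ and at least $\alpha s$ of $\zeta_{1},\dots,\zeta_{s}$ are signed sums of length at most $h$, then $\zeta$ is a finite sum of elementary $Q$-sequences.
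\end{lem}

\begin{proof}
We use induction on $h$. The case $h=0$ is vacuous. Choose $L$ so large that Lemma \ref{lem:block} holds with density $\alpha/8$, and that the present lemma holds for $(h-1,\alpha/4)$ with $s=L$.

For each $I\subset\{1,\dots,L\}$, the tuples $(y_{i})_{i\in I}$ which extend to $Q$-sequences are those satisfying a finite list of equations $\sum_{i}c_{i}y_{i}=0$ with $c_{i}\in\Q$. Take $\Delta$ from Lemma \ref{lem:gap}, with $H=hL$ and with $\mathcal{Y}$ the set of all the vectors $\pm c_{i}m$ arising in this way.

Call a block \emph{dense} if the set $I$ of its indices at which $\zeta$ is a signed sum of length at most $h$ has at least $\alpha L/2$ elements. Consider the set of all exponents occurring in these sums. It has at most $hL$ elements.

Suppose first that in some dense block two consecutive elements of this set differ by at least $\Delta$. For $i\in I$ split $\zeta_{i}=\zeta_{i}^{-}+\zeta_{i}^{+}$ into the terms below and above this gap. By Lemma \ref{lem:gap}, both tuples $(\zeta_{i}^{\pm})_{i\in I}$ satisfy the equations. So they extend to $Q$-sequences $\zeta^{\pm}$ in $\Q^{d}$, and $\zeta=\zeta^{-}+\zeta^{+}$ by Lemma \ref{lem:block}. Neither sequence is zero, since signed sums are nonzero. So each has fewer than $\alpha L/8$ zeros in the block. At the remaining indices of $I$, of which there are at least $\alpha L/4$, both $\zeta_{i}^{-}$ and $\zeta_{i}^{+}$ are signed sums of length at most $h-1$. The induction hypothesis applies to suitable shifts of $\zeta^{-}$ and $\zeta^{+}$. Shifts of elementary sequences are elementary, so we are done.

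Otherwise, in every dense block all the exponents lie in an interval of length $hL\Delta$. Then the position of $I$ in the block and the tuple $(\zeta_{i})_{i\in I}$, taken up to multiplication by a power of $g$, have boundedly many possibilities. There are at least $\alpha s/(2L)-1$ dense blocks, so for large $s$ two of them agree. As in Lemma \ref{lem:orbit} we get $\sigma^{a}\zeta=g^{b}\zeta$, and $\zeta$ is itself elementary.
\end{proof}

\begin{prop}\label{prop:decay}
Let $S$ be an ergodic matrix, and suppose that $m$ is not shared by $S$ and $T$. Then for every $0\ne k\in\Q^{d}$,
\[
\frac{1}{N}\sum_{n=1}^{N}u((S^{*})^{n}k)\to0.
\]
\end{prop}

\begin{proof}
Suppose not. Let $B$ be a nondegenerate power of $S^{*}$. Replace $k$ by a suitable $(S^{*})^{j}k$, and put $\zeta_{n}=B^{n}k$. Then there is $h$ such that, for all $n\ge1$ in a set $D$ of positive upper density, $\zeta_{n}$ is a signed sum of length at most $h$ with nonnegative exponents.

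Let $Q$ be the minimal polynomial of $k$ under $B$, and let $Z$ be the rational span of the $\zeta_{n}$. Thus $\deg Q=\dim Z$. The image of $\zeta$ in $\Q^{d}/Z_{m}$ vanishes on $D$, so it is zero by Lemma \ref{lem:block}. Hence $Z\subset Z_{m}$.

By Lemma \ref{lem:split}, $\zeta$ is a sum of elementary $Q$-sequences. Let $Y$ be one of them, with $\sigma^{a}Y=g^{b}Y$. Then $Q_{a}(g^{b})$ annihilates a signed sum $P(g)m$. Since $P(g)$ is invertible, $Q_{a}(g^{b})m=0$. No root of $Q$ is a root of unity, so $b\ne0$. As $g$ is a polynomial in $g^{b}$, the minimal polynomial of $m$ under $g^{b}$ has degree $\dim Z_{m}\ge\deg Q_{a}$. It follows that $Z=Z_{m}$, and that $Q_{a}$ is the characteristic polynomial of $g^{b}|_{Z_{m}}$.

The spectral radius of $B|_{Z}$ is greater than one. Comparing spectral radii, we see that $b/a$ is the same for all summands with $b>0$, and likewise for all summands with $b<0$. So we may write $\zeta=Y^{+}+Y^{-}$, where $\sigma^{a}Y^{\pm}=g^{b_{\pm}}Y^{\pm}$ with a common $a\ge1$ and $b_{-}<0<b_{+}$.

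Choose $j$ so that $an+j\in D$ for infinitely many $n$. For these $n$, the vector
\[
g^{nb_{+}}Y_{j}^{+}+g^{nb_{-}}Y_{j}^{-}
\]
is a signed sum of length at most $h$ with nonnegative exponents. Applying Lemma \ref{lem:gap} to the gap between $nb_{-}$ and $0$ gives $Y_{j}^{-}=0$. Then $Y^{-}$ vanishes on $a\Z+j$, and so $Y^{-}=0$ by Lemma \ref{lem:block}.

Thus $B^{a}\zeta_{n}=g^{b_{+}}\zeta_{n}$ for all $n$. That is, $B^{a}=g^{b_{+}}$ on the invariant space $Z=Z_{m}$. Hence $m$ is shared by $S$ and $T$, which is a contradiction.
\end{proof}

\subsection{Sparse products}

We use the criterion of Davenport, Erd\H{o}s and LeVeque \cite{DEL}. If $A_{N}$ is the average of the first $N$ terms of a sequence of unimodular functions on a probability space, and $\sum_{N}N^{-1}\Vert A_{N}\Vert_{2}^{2}<\infty$, then $A_{N}\to0$ almost everywhere.

\begin{prop}\label{prop:sparse}
Let $\mathcal{S}$ be a family of ergodic matrices, none of which shares $m$ with $T$. Then there is $\J$ such that $\nu_{\J}$-a.e. point is $S$-normal for all $S\in\mathcal{S}$ and is not $T$-normal. Moreover, every set of positive $\nu_{\J}$-measure has Hausdorff dimension at least $d-\log2/\log|\gamma|$.
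\end{prop}

\begin{proof}
Consider the countably many pairs $(S,k)$ with $S\in\mathcal{S}$ and $k\ne0$, for which $B^{n}k\in\Z^{d}$ for all $n\ge0$, where $B=S^{*}$. For each $S$ these $k$ include all nonzero multiples of some fixed integer. By Lemma \ref{lem:powers}, $S$-normality follows once
\[
A_{N}(x):=\frac{1}{N}\sum_{n=1}^{N}e(\ip{B^{n}k}{x})\to0
\]
for all of them. Fix such a pair, and put $\delta(N)=\sup_{\J}\Vert A_{N}\Vert_{L^{2}(\nu_{\J})}$. Averaging over $H$ consecutive shifts and using Cauchy--Schwarz, we get
\[
\delta(N)\le\frac{2H}{N}+\Bigl(\frac{1}{H^{2}}\sum_{i,i'=1}^{H}\frac{1}{N}\sum_{n=1}^{N}u\bigl(B^{n}(B^{i}-B^{i'})k\bigr)\Bigr)^{1/2}.
\]
For $i\ne i'$ the vector $(B^{i}-B^{i'})k$ is nonzero. So Proposition \ref{prop:decay} gives $\limsup\delta(N)\le H^{-1/2}$. Hence $\delta(N)\to0$.

Some linear functional takes $B^{n}k$ to $\beta^{n}$ for all $n$, where $|\beta|>1$. So $|\beta|^{n}/C\le|(B^{n}-B^{n'})k|\le C^{n}$ for $1\le n'<n$. Together with \eqref{eq:diss}, this gives an integer $E=E(S,k)\ge2$ with the following property. If $(B^{n}-B^{n'})k$ is a signed sum whose exponents are nonnegative, with largest exponent $j$, then
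\begin{equation}\label{eq:range}
n/E\le j+1\le En.
\end{equation}

Enumerate the pairs $(S,k)$. Choose integers $N_{i+1}>2N_{i}\ge2$ growing so fast that, for each of the first $i$ pairs, $\delta(N)^{2}\le2^{-i}$ whenever $N\ge N_{i}/E$. Let $\J=\bigcup_{i}[N_{i},2N_{i})\cap\Z$. All norms below are taken in $L^{2}(\nu_{\J})$.

Fix a pair, let $N$ be large, and let $i$ be the largest index with $N_{i}\le EN$. Put $N'=2EN_{i}$. Suppose that $n'<n\le N$ and $\widehat{\nu_{\J}}((B^{n}-B^{n'})k)\ne0$. By \eqref{eq:range}, the largest exponent is less than $N_{i+1}$. So it is less than $2N_{i}$, and hence $n\le N'$. For $N>N'$ it follows that
\[
N^{2}\Vert A_{N}\Vert^{2}=N'^{2}\Vert A_{N'}\Vert^{2}+N-N'.
\]
Thus in all cases
\[
\Vert A_{N}\Vert^{2}\le\frac{1}{N}+2^{-i}\min\{1,N'/N\}^{2}.
\]
The sum of $N^{-1}\min\{1,N'/N\}^{2}$ over $N\ge N_{i}/E$ is bounded independently of $i$. Hence $\sum_{N}N^{-1}\Vert A_{N}\Vert^{2}<\infty$, and almost every point is $S$-normal for all $S\in\mathcal{S}$.

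The functions $e(\ip{g^{j}m}{x})-1/2$, $j\in\J$, are orthogonal and have norm at most one. Since $\sum_{i}1/N_{i}<\infty$, the average of $e(\ip{g^{j}m}{x})$ over $N_{i}\le j<2N_{i}$ tends to $1/2$ almost everywhere. By Lemma \ref{lem:powers}, almost no point is $T$-normal.

Finally, fix $x_{0}$ and $n\ge1$. A product of Fej\'er kernels gives a trigonometric polynomial $F\ge0$ with frequencies of norm at most $Cn$, with $\int F\,dx\le Cn^{-d}$, and with $F\ge1$ on the ball of radius $1/(4n)$ about $x_{0}$. By \eqref{eq:diss}, only the factors of $\nu_{\J}$ with $|\gamma|^{j}\le Cn$ affect $\int F\,d\nu_{\J}$. Each factor is at most $2$. So this ball has measure at most $Cn^{-d+\log2/\log|\gamma|}$, and the mass distribution principle gives the last assertion.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:schmidt}]
Suppose that some $0\ne m\in\Z^{d}$ is shared by $T$ with no member of $\mathcal{S}$. This property does not change when $m$ is replaced by a multiple. Apply Proposition \ref{prop:sparse} with larger and larger admissible $q$. Then $|\gamma|\to\infty$, so $\bigcap_{S\in\mathcal{S}}\cN(S)\setminus\cN(T)$ has dimension $d$.

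Suppose instead that every such $m$ is shared, and let $x$ be $S$-normal for all $S\in\mathcal{S}$. Let $g=(T^{*})^{q}$ be nondegenerate, and fix $m\ne0$. There are $S\in\mathcal{S}$ and $r,s\ge1$ with $(S^{*})^{rn}m=g^{sn}m$ for all $n\ge0$. So $(S^{*})^{r}=g^{s}$ on the span of the vectors $g^{sn}m$. This span contains every $g^{j}m$, since $g$ is a polynomial in $g^{s}$. Thus $g^{sn+j}m=(S^{*})^{rn}g^{j}m$ for $0\le j<s$. By Lemma \ref{lem:powers} for $S$, the averages of $e(\ip{g^{n}m}{x})$ tend to $0$. By the same lemma for $T$, the vector $x$ is $T$-normal.

It remains to treat a single matrix $S$. If $S^{r}=T^{s}$ then every $m$ is shared. Assume that $S^{r}\ne T^{s}$ for all $r,s\ge1$, and let
\[
E_{r,s}=\{m\in\Q^{d}:(S^{*})^{rn}m=(T^{*})^{sn}m\text{ for all }n\ge0\}.
\]
This is a proper subspace. It is invariant under $(S^{*})^{r}$ and $(T^{*})^{s}$, and these maps agree on it. If it is nonzero, then $|\beta|^{r}=|\lambda|^{s}$ for some eigenvalues $\beta$ of $S$ and $\lambda$ of $T$ of modulus greater than one. This leaves finitely many possibilities for $r/s$. Since $E_{r,s}\subset E_{nr,ns}$, the spaces with a given ratio are all contained in one of them. So the shared vectors lie in finitely many proper subspaces, and some $m\in\Z^{d}\setminus\{0\}$ is not shared.
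\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that (2) fails, and fix $p>0$ and a surjective affine map $\pi$ with linear part $\pi_{0}$. Choose $q$ so that $T^{q}$ is nondegenerate. Let $Q$ be the factor of the characteristic polynomial of $T^{q}$ which contains the roots of modulus greater than one. If $c(Q)>0$, then Propositions \ref{prop:red} and \ref{prop:disc} give a P.V. factor whose multiplier is commensurable with an eigenvalue of $T$. Hence $c(Q)=0$.

For $0\ne k\in\Z^{d'}$, split $k$ into its expanding component for $T^{*}$ and the rest. This gives
\[
\ip{k}{T^{qn}\pi(x)}=\ip{\zeta_{n}+\eta_{n}}{x}+t_{n},
\]
where $\zeta$ is a $Q$-sequence and $\eta_{n}$ grows at most polynomially. The expanding component is nonzero and $\pi_{0}^{*}$ is injective, so $\zeta\ne0$. By Proposition \ref{prop:weyl} and Lemma \ref{lem:powers}, the measure $\pi\mu_{p}$ is pointwise $T$-normal.

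Conversely, suppose that $\Phi$ has a P.V. factor with multiplier $\theta$, and that $\theta^{a}=\lambda^{b}$ for an eigenvalue $\lambda$ of $T$. Let $\xi_{n}$ and $C_{2}$ be as in Proposition \ref{prop:constr}. Let $R$ be the minimal polynomial of $\theta^{a}$. Its roots of modulus greater than one are the distinct values $\beta_{1},\dots,\beta_{h}$ of the numbers $\theta_{j}^{a}$, and its other roots have modulus less than one. We have $\xi_{an}=\sum_{i}\beta_{i}^{n}w_{i}$, where the $w_{i}\in\C^{d}$ are linearly independent.

Choose $0\ne m\in\Z^{d'}$ with $R((T^{*})^{b})m=0$. Since $R$ is irreducible, it is the minimal polynomial of $m$ under $(T^{*})^{b}$. So
\[
(T^{*})^{bn}m=\sum_{i=1}^{h}\beta_{i}^{n}m_{i}+o(1),
\]
with linearly independent $m_{i}\in\C^{d'}$. Both sequences are real, so the linear map $m_{i}\mapsto w_{i}$ commutes with complex conjugation. As $d'\le d$, it extends to an injective real linear map $\R^{d'}\to\R^{d}$. Let $\pi$ be the transpose of this extension. Then $\pi$ is surjective, and $\ip{m}{T^{bn}\pi x}=\ip{\xi_{an}}{x}+o(1)$ for every $x$.

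Take $p>0$ with $aC_{2}(1-p_{1})<1/4$. By Proposition \ref{prop:constr}, for $\mu_{p}$-a.e. $x$ the averages of $\dz{\ip{m}{T^{bn}\pi x}}$ have upper limit less than $1/4$. If $\pi x$ were $T$-normal, they would converge to $1/4$ by Lemma \ref{lem:powers} and Weyl's criterion. Hence $\pi\mu_{p}(\cN(T))=0$.
\end{proof}

\end{document}
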